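\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newcommand{\bR}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\bU}{\mathbb U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\gbar}{\overline g}
\newcommand{\scal}{\mathrm{Scal}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
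\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A localized positive mass theorem]
{A localized positive mass theorem for asymptotically anti-de Sitter initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hyperbolic positive mass theorem constrains only $n+1$ moments of the mass aspect function. We prove a sharp inequality for the restriction of this function to each round ball at infinity. For asymptotically anti-de Sitter initial data satisfying the dominant energy condition, a weighted integral of the mass aspect over the ball is at least twice the renormalized least area of the hypersurfaces spanning its boundary. This is the positivity of the energy of entanglement wedges predicted by Lashkari, Lin, Ooguri, Stoica and Van Raamsdonk. It holds in every dimension $n\geq3$, allows trapped boundaries, and requires no spin structure, no maximality and no assumption on the evolution. The main step is a deformation theorem: under a strict form of the energy condition, the metric of the data can be increased on a compact set so that its scalar curvature exceeds $-n(n-1)$.
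\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The positive mass theorem turns a pointwise condition on matter into a global statement about geometry. Schoen and Yau proved it first for asymptotically Euclidean manifolds of non-negative scalar curvature \cite{SY79}, and then for initial data satisfying the dominant energy condition, by a reduction based on Jang's equation \cite{SY81}. Witten found a proof using spinors \cite{Witten}, and Brendle and Wang recently gave a proof valid in all dimensions \cite{BW}.

The theorem has a counterpart for asymptotically hyperbolic manifolds with $\scal\geq-n(n-1)$ \cite{Wang,CH,CD,HKLZ} and, in the spin case, for asymptotically anti-de Sitter initial data \cite{Maerten}. Here the mass comes from a density on the sphere at infinity. Write the hyperbolic metric on the unit ball as $b=\rho^{-2}\delta$, with $\rho=(1-|x|^2)/2$. In Wang's setting, $e=g-b$ equals $\rho^{n-2}\bar e$ near infinity, where $\bar e$ is smooth up to the boundary and tangential, and the \emph{mass aspect function} is $m=\tr_\delta\bar e$ on $\bS^{n-1}$. Gicquaud and Sakovich \cite{GS} extended it to much weaker asymptotics, as a distribution $P(e,\cdot)$ which in Wang's setting is $P(e,v)=n\int mv\,d\mu^\sigma$.

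The positive mass theorem says that $P(e,v)\geq0$ when $v$ is a non-negative affine function. It does not say what the mass aspect in a given region measures. An answer is suggested by holography. For a round ball $B=\{x\in\bS^{n-1}:x\cdot x_0>\cos\theta\}$, put
\[
v_B(x)=\frac{(x\cdot x_0-\cos\theta)_+}{\sin\theta}.
\]
Let $\cA(B)$ be the least area of a hypersurface homologous to $B$, minus the area of the corresponding hyperplane of $\bH^n$. The expected inequality is
\begin{equation}\label{eqMain}
P(e,v_B)\geq2\cA(B),\qquad\text{that is,}\qquad n\int_Bm\,v_B\,d\mu^\sigma\geq2\cA(B).
\end{equation}
Lashkari, Lin, Ooguri, Stoica and Van Raamsdonk \cite[Equation (24)]{LLOSV} identified the difference of the two sides, up to the factor $8G$, with a quantum relative entropy. They concluded that \eqref{eqMain} must hold in every spacetime that has a holographic dual. Their formula involves an extremal surface of the spacetime. It takes the form \eqref{eqMain} on any slice in which this surface minimizes area, as in Wall's maximin description \cite{WallMaximin}. It was suggested that the inequality should be a theorem of classical general relativity under a standard energy condition \cite{VR}. Its relation to energy conditions has been studied for perturbations of anti-de Sitter space \cite{LVR} and under symmetry assumptions \cite{LRSV}.

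Our purpose is to prove \eqref{eqMain} for asymptotically anti-de Sitter initial data $(M,g,K)$ satisfying the dominant energy condition (Theorem \ref{thmMain}). The dimension $n\geq3$ is arbitrary, $M$ need not be spin, and it may have a weakly trapped boundary. We only assume $|e|+|De|+|K|=O(\rho^\tau)$ with $\tau>n/2$, together with the usual integrability condition. For $\tau\leq n-2$ the two sides of \eqref{eqMain} may diverge separately, but their difference has an ADM-style definition and the theorem applies to it.

The main difficulty is that the scalar curvature of $g$ has no useful lower bound. We overcome it by a result which involves no asymptotic model (Theorem \ref{thmReduction}). When $\partial M=\emptyset$ it reads as follows, with $\mu$ and $J$ the energy and momentum densities. \emph{If $(M,g,K)$ is complete, $\mu>|J|$, and $\mu-|J|>(\tr K)^2$ outside a compact set, then there is a smooth metric $g^+$ such that}
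\begin{equation}\label{eqReduction}
\scal^{g^+}>-n(n-1),\qquad g^+\geq g,\qquad g^+=g\ \text{ outside a compact set.}
\end{equation}
So the second fundamental form can be discarded while no area decreases and the entire mass aspect is kept.

The closest earlier work is OpenAI's proof of the spacetime Penrose inequality, including its three-dimensional anti-de Sitter version \cite{OAI1,OAI2}. It couples the generalized Jang graph of Bray and Khuri \cite{BK} to a conformal factor. We take from it the form of the deformation, the large parameter in the warping factor, the rank-one modification of the trace operator, and the idea of a lower barrier for the conformal factor. The deformations there control the total mass and the area of compact enclosing hypersurfaces. For \eqref{eqMain} we must control a weight vanishing on an open set and the area of non-compact hypersurfaces. The new point is that the deformation can be confined to a compact set. We achieve this by an absorption term whose strength obeys a Riccati inequality, as in shielding arguments \cite{LUY}. The negative cosmological constant also allows a short existence proof, so no result of \cite{OAI1,OAI2} is used.

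We do not classify the equality cases. It is also predicted in \cite{LLOSV} that the energy is monotone under inclusion of balls, and we do not address this for general spacetimes.

The paper is organized as follows. Section \ref{secPrelim} defines the energy of a ball and extends the positive mass theorem to Lipschitz metrics. Section \ref{secReduction} proves \eqref{eqReduction}. Section \ref{secSymmetric} treats the case $K=0$, which is needed as an intermediate step. The main theorem is proved in Section \ref{secMain}.

\section{Preliminaries}\label{secPrelim}

Manifolds are smooth, connected and orientable, of dimension $n\geq3$, with compact and possibly empty boundary. We abbreviate $q=n-1$. The mean curvature $H$ of $\partial M$ is the divergence of the unit normal $\nu$ pointing into $M$.

\begin{definition}\label{defData}
An \emph{initial data set} $(M,g,K)$ consists of a smooth complete metric $g$ and a smooth symmetric 2-tensor $K$. We set
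\[
2\mu=\scal^g+n(n-1)+(\tr K)^2-|K|^2,\qquad J=\divg\big(K-(\tr K)g\big).
\]
The \emph{dominant energy condition} is $\mu\geq|J|$. The boundary is \emph{weakly} (resp.\ \emph{strictly}) \emph{trapped} if on each of its components there is a sign $\iota=\pm1$ such that $H+\iota\tr_{\partial M}K\leq0$ (resp.\ $<0$).
\end{definition}

Except in Section \ref{secReduction}, the complement of a compact subset of $M$ is identified with the complement of a compact subset of $\bH^n$, and is called the end. We extend $b$ and $\rho>0$ smoothly to $M$, and denote the connection of $b$ by $D$. A tensor belongs to $C^\infty_\tau$ if it and each of its derivatives are $O(\rho^\tau)$.

\subsection{A semilinear formula for the scalar curvature}
For a metric $g$, let $\omega=d\mu^g/d\mu^b$ and let $\fg=\omega^2g^{-1}$ be the Landau--Lifshitz variable. The map $g\mapsto\fg$ is a bijection onto positive definite tensors. Since $D_j\fg^{ij}=-\omega^2g^{ik}g^{jl}(D_jg_{kl}-D_kg_{jl})$, the computation in \cite[Section 2.2]{GS} gives
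\begin{equation}\label{eqSemilinear}
\fs(g):=\omega^2\big(\scal^g+n(n-1)\big)=-D_iD_j\fg^{ij}+Q(x,\fg,D\fg),
\end{equation}
with $Q$ smooth. This defines $\fs(g)$ as a distribution when $g$ is locally Lipschitz.

\begin{definition}
A metric $g$ is \emph{admissible of order} $\tau>n/2$ if it is locally Lipschitz, smooth near $\partial M$, the tensor $e=g-b$ satisfies $|e|+|De|\leq C\rho^\tau$, and $\rho^{-1}\fs(g)$ is a finite signed measure.
\end{definition}

On the end, define $\hat e$ by $\fg^{ij}=(1+\tr\hat e)b^{ij}-\hat e^{ij}$. Then $\hat e-e$ and its first derivative are $O(\rho^{2\tau})$, and
\begin{equation}\label{eqLinearized}
\fs(g)=\cS\hat e+O(\rho^{2\tau}),\qquad \cS e:=\divg\divg e-\Delta\tr e+q\tr e,
\end{equation}
where the operators are those of $b$.

\subsection{The energy of a ball}
Lapse functions are the solutions of $\hess V=Vb$ on $\bH^n$. To a round ball $B$ corresponds the lapse function with $|DV|^2-V^2=1$ such that $\rho V_+$ has boundary value $v_B$. Then $V=\sinh z$, where $z$ is the signed distance to the hyperplane $\Sigma_V=\{V=0\}$.

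By a cutoff we mean a smooth compactly supported $\chi:\bH^n\to[0,1]$ which equals $1$ near the complement of the end. We also regard it as a function on $M$. Sequences $(\chi_k)$ of cutoffs have uniformly bounded gradients and equal $1$ on an exhaustion. Following \cite{GS}, set
\begin{gather*}
\bU(e,V)=V(\divg e-d\tr e)+(\tr e)\,dV-e(DV,\cdot),\\
p(e,V)=\lim_{k\to\infty}\int\bU(e,V)(-D\chi_k)\,d\mu^b.
\end{gather*}
The mass aspect is $P(e,v)=p(e,\mathcal Dv)$, where $\mathcal Dv$ is the solution of $\Delta V=nV$ such that $\rho V$ has boundary value $v$.

A \emph{competitor} for $B$ is a set $\Omega\subset M$ of locally finite perimeter which agrees with $\{V>0\}$ outside a compact set. Its reduced boundary $\partial\Omega$ is taken in an open extension of $M$, so the part lying on $\partial M$ is counted. We put
\[
I(V,\Omega,\chi)=\int_{\{V>0\}}\bU(e,V)(-D\chi)\,d\mu^b-2\int_{\partial\Omega}\chi\,dA^g+2\int_{\Sigma_V}\chi\,dA^b.
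\]
We have $\divg\bU(e,V)=V\cS e$, and $\bU(e,V)(DV)=\tr_{\Sigma_V}e$ on $\Sigma_V$. Hence, for compactly supported $\theta$,
\begin{equation}\label{eqParts}
\int_{\{V>0\}}\bU(e,V)(-D\theta)\,d\mu^b=\int\theta V_+\,\cS e\,d\mu^b+\int_{\Sigma_V}\theta\tr_{\Sigma_V}e\,dA^b.
\end{equation}
This holds for any Lipschitz tensor $e$ such that $\cS e$ is a measure, in particular for $\hat e$. On $\Sigma_V$ we also have $2(dA^g-dA^b)=(\tr_{\Sigma_V}e+O(|e|^2))\,dA^b$, so the terms on $\Sigma_V$ which are linear in $e$ cancel. Thus, if $\Omega=\{V>0\}$ near the support of $\theta=\chi'-\chi$,
\begin{equation}\label{eqTail}
\begin{aligned}
I(V,\Omega,\chi')-I(V,\Omega,\chi)&=\int\theta V_+\,\fs(g)\,d\mu^b\\
&\quad+O\Big(\int_{\supp\theta\cap\{V>0\}}(1+V)\rho^{2\tau}d\mu^b+\int_{\supp\theta\cap\Sigma_V}\rho^{2\tau}dA^b\Big),
\end{aligned}
\end{equation}
with a constant independent of $V$. As $2\tau>n$, all the integrands are integrable over the end. So the limit below exists and is independent of $(\chi_k)$.

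\begin{definition}\label{defEnergy}
The \emph{energy} of $B$ is $\displaystyle\cE(g,B)=\sup_\Omega\lim_{k\to\infty}I(V,\Omega,\chi_k)$, where $\Omega$ ranges over the competitors for $B$.
\end{definition}

The supremum is finite by Claim \ref{clLayer} in Section \ref{secSymmetric}.

\begin{lemma}\label{lmSplit}
If $\tau>n-2$, the limits defining $P(e,v_B)$ and
\[
\cA(B):=\inf_\Omega\lim_{k\to\infty}\Big(\int_{\partial\Omega}\chi_k\,dA^g-\int_{\Sigma_V}\chi_k\,dA^b\Big)
\]
exist, and $\cE(g,B)=P(e,v_B)-2\cA(B)$.
\end{lemma}

\begin{proof}
The function $\rho^\tau$ is now integrable on $\Sigma_V$, so the area terms converge by themselves. Let $w$ be the decaying solution of $w''+q\tanh(z)w'=nw$ on $[0,\infty)$ with $w'(0)=-1/2$. Then $V_++w(|z|)$ is a $C^1$ solution of $\Delta V=nV$, and so equals $\mathcal Dv_B$. We have $|w|+|w'|=O(\cosh^{-n}z)$ and $d\mu^b=\cosh^qz\,dz\,dA^b$. Therefore $\bU(e,w(|z|))$ is integrable and does not contribute to the limit.
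\end{proof}

\subsection{Approximation by smooth metrics}

\begin{proposition}\label{propDensity}
Let $g$ be admissible of order $\tau<n$, with $\fs(g)\geq0$ and $H\leq0$, and let $n/2<\tau'<\tau$. There are smooth metrics $g_j=b+e_j$ converging uniformly to $g$ such that:
\begin{enumerate}[label=(\roman*)]
\item $e_j\in C^\infty_{\tau'}$, and $|e_j|+|De_j|\leq C\rho^{\tau'}$ with $C$ independent of $j$;
\item $\fs(g_j)$ is non-negative and compactly supported, and the integrals of $\rho^{-1}\fs(g_j)$ outside large compact sets are small uniformly in $j$;
\item $\partial M$ has $H<0$ for $g_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $p>n$, and let $X^l$ be the space with norm $\sup_x\rho(x)^{-\tau'}\|w\|_{W^{l,p}(B_1(x))}$. In $X^2$ we impose $\partial_\nu w=0$. We claim that $-\Delta^g+n:X^2\to X^0$ is an isomorphism. For the lapse function $V^0=\rho^{-1}-1$ we have
\begin{equation}\label{eqPowers}
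(-\Delta^b+n)(V^0)^{-\gamma}=(1+\gamma)(n-\gamma)(V^0)^{-\gamma}+\gamma(\gamma+1)(V^0)^{-\gamma-2}.
\end{equation}
So the minimum of $(V^0)^{-\tau'}$ and a small constant is a supersolution. It gives solvability, by exhaustion, for right-hand sides which are $O(\rho^{\tau'})$. The general case reduces to this one by subtracting local solutions glued with a partition of unity, because $W^{2,p}\subset C^1$. Uniqueness follows from the maximum principle.

Now mollify $\fg-b^{-1}$ in the charts of a uniformly regular atlas, except next to $\partial M$, and sum with a partition of unity. The second order part of \eqref{eqSemilinear} has constant coefficients in each chart, and the mollified tensors converge in $W^{1,p}_{loc}$ with bounded gradients. Hence $\fs$ of the mollified metric differs from the non-negative mollification of $\fs(g)$ by a term tending to zero in $L^p_{loc}$.

Multiply the mollified tensor by $\chi_j$, where $(\chi_j)$ is bounded in $C^2$. This creates an error $O(\rho^\tau)$ where $0<\chi_j<1$. Finally, multiply the resulting metric by $e^{\psi/j}$, where $\psi$ is supported near $\partial M$ and $\partial_\nu\psi<0$. If the mollification scale tends to zero fast enough, we obtain smooth metrics $\hat g_j$, equal to $b$ near infinity, with
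\[
\scal^{\hat g_j}+n(n-1)=\omega_j^{-2}\chi_j\fs_j+r_j,\qquad r_j\to0\ \text{ in }X^0,
\]
where $\fs_j\geq0$ is the mollification of $\fs(g)$. The operators $\Delta^{\hat g_j}:X^2\to X^0$ converge to $\Delta^g$ in norm. By the contraction principle, there are solutions $w_j\to0$ in $X^2$ of
\[
-2q\Delta^{\hat g_j}w-q(q-1)|dw|^2+nq(e^{2w}-1)=-r_j,
\]
and they lie in $C^\infty_{\tau'}$ by elliptic regularity. The metrics $g_j=e^{2w_j}\hat g_j$ satisfy $\fs(g_j)=e^{2qw_j}\chi_j\fs_j$ and have the stated properties.
\end{proof}

We use the following case of \cite[Theorem 1.1]{HKLZ}, which builds on \cite{BW}. Suppose that $\partial M=\emptyset$, that $g$ is smooth with $e\in C^\infty_\tau$ for some $\tau>n/2$, and that $\fs(g)$ is non-negative and compactly supported. Then $p(e,V)\geq0$ for every positive lapse function $V$. For spin manifolds, and so for $n=3$, this is already contained in \cite{CH}.

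\begin{proposition}\label{propPMT}
If $\partial M=\emptyset$ and $g$ is admissible with $\fs(g)\geq0$, then $p(e,V)\geq0$ for every positive lapse function $V$.
\end{proposition}

\begin{proof}
Take $g_j$ as above. For fixed $k$, the integral $\int\bU(e_j,V)(-D\chi_k)\,d\mu^b$ converges to the one for $e$, since $De_j\to De$ weakly. By the computation giving \eqref{eqTail}, its limit as $k\to\infty$ is uniform in $j$. So $p(e,V)=\lim_jp(e_j,V)\geq0$.
\end{proof}

\section{Removing the second fundamental form}\label{secReduction}

Let $M^+=M\cup([-1,0]\times\partial M)$ be obtained by attaching a collar to each boundary component. This section is devoted to the following theorem.

\begin{theorem}\label{thmReduction}
Let $(M,g,K)$ be a non-compact initial data set whose boundary is empty or strictly trapped. Assume that $\mu>|J|$ on $M$ and that $\mu-|J|>(\tr K)^2$ outside a compact set. Then there is a smooth metric $g^+$ on $M^+$ such that:
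\begin{enumerate}[label=(\roman*)]
\item $\scal^{g^+}>-n(n-1)$, and $\partial M^+$ is totally geodesic;
\item $g^+=g$ outside a compact set;
\item $g^+\geq g$ on $M$, and the retraction $(M^+,g^+)\to(M,g)$ is $1$-Lipschitz.
\end{enumerate}
\end{theorem}

\noindent\fbox{\parbox{0.97\textwidth}{In this section, operators and norms without a label refer to $g$. The construction depends on a large parameter $N$, and later on $L$ and $\eta$. The letter $\Pi$ stands for a bound $CN^l$, which may change from line to line, with $C$ and $l$ independent of $N$, $L$ and $\eta$.}}

\subsection{A scalar curvature identity}
For the moment let $(g,K)$ be arbitrary data on a closed manifold. To smooth functions $f$ and $t$ we associate
\begin{gather*}
\varphi=e^{Nt},\quad W=\sqrt{1+\varphi^2|df|^2},\quad u=\varphi W,\quad \xi=\frac{\varphi\nabla f}{W},\quad a=|\xi|,\\
\gbar=g+\varphi^2df^2,\quad \hat g=e^{2t}\gbar,\quad \cH=\frac{\varphi}{W}\hess f,\quad Z=qt+\log W,\\
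A=g^{-1}-\beta\,\xi\otimes\xi\quad\text{with}\quad\beta=\frac{q+N}{q+Na^2},\qquad F=\tr_A(\cH-K).
\end{gather*}
Note that $1-a^2=W^{-2}$ and $\gbar^{-1}=g^{-1}-\xi\otimes\xi$. We use orthonormal frames in which $\xi$ is $a$ times the first vector. The indices $\alpha,\alpha'$ run over the remaining directions. Then $A$ is diagonal, with $A^{\alpha\alpha}=1$ and
\[
A^{11}=\lambda:=\frac{q}{W^2(q+Na^2)},\qquad \frac1{1+N}\leq\lambda W^2\leq1.
\]

\begin{lemma}\label{lmIdentity}
If $N\geq2q$, there is a function $T\geq0$ such that
\begin{equation}\label{eqIdentity}
\begin{aligned}
e^{2t}\big(\scal^{\hat g}+nq\big)&=2(\mu-J(\xi))+nq(e^{2t}-1)+2\xi(F)+F^2+2F\tr K\\
&\qquad+T-\frac2u\divg\big(uA(dZ-K(\xi))\big)
\end{aligned}
\end{equation}
and
\begin{equation}\label{eqControl}
|dt|_{\gbar}+|A\,dZ|+u^{-1}\big|\divg(uAK(\xi))\big|+\varphi|\Delta^{\gbar}f|\leq\Pi(1+\sqrt T).
\end{equation}
\end{lemma}

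\begin{proof}
Write $\pi(S)=S-(\tr S)g$, and set
\[
Y=u\xi=\varphi^2\nabla f,\qquad h=\frac1{2u}\mathcal L_Yg=\cH+N(\xi\otimes dt+dt\otimes\xi).
\]
The static Lorentzian metric $-\varphi^2(dx^0+df)^2+\gbar$ induces the data $(g,h)$ on $\{x^0=0\}$, and $\partial_0=u\mathbf n-Y$, where $\mathbf n$ is the unit normal. Its Einstein tensor takes the value $\frac12u\,\scal^{\gbar}$ on $(\partial_0,\mathbf n)$. So the Gauss and Codazzi equations give
\[
u\,\scal^{\gbar}=u\big(\scal^g-\langle\pi(h),h\rangle\big)-2(\divg\pi(h))(Y).
\]
With $S=h-K$, this becomes a form of the identity of Bray and Khuri \cite{BK}:
\[
\scal^{\gbar}+nq=2(\mu-J(\xi))+|S|^2-(\tr S)^2-2u^{-1}\divg(u\,\pi(S)\xi).
\]
Moreover, $e^{2t}\scal^{\hat g}=\scal^{\gbar}-2q\Delta^{\gbar}t-q(q-1)|dt|^2_{\gbar}$ and $\Delta^{\gbar}t=u^{-1}\divg(u\,\gbar^{-1}dt)-N|dt|^2_{\gbar}$.

Put $y=\lambda(\cH-K)_{11}$, so that $\sum_\alpha S_{\alpha\alpha}=F-y$. From
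\begin{equation}\label{eqdZ}
dZ=(q+Na^2)\,dt+\cH(\xi),
\end{equation}
a comparison of components shows that
\[
\pi(S)\xi+q\,\gbar^{-1}dt=A(dZ-K(\xi))-F\xi.
\]
Since $\divg(u\xi)=u\tr h$, we obtain \eqref{eqIdentity} with
\[
T=|S|^2-(\tr S)^2+2F\tr S-F^2+q(2N-q+1)|dt|^2_{\gbar}.
\]
We substitute $S_{11}=y/\lambda+2Nat_1$, and set $y'=Wy$ and $t'=t_1/W$. This gives
\begin{align*}
T&=\sum S_{\alpha\alpha'}^2+2\sum S_{1\alpha}^2+q(2N-q+1)\sum t_\alpha^2\\
&\qquad+(1+a^2)y'^2+\frac{2N}q(ay'+qt')^2-q(q-1)t'^2.
\end{align*}
As $q^2t'^2\leq\frac32a^2y'^2+3(ay'+qt')^2$, the second line is at least $\frac12y'^2+t'^2$. Thus $T\geq0$, and
\[
\cH_{\alpha\alpha'},\quad\cH_{1\alpha},\quad t_\alpha,\quad\cH_{11}/W,\quad t_1/W
\]
are bounded by $\Pi(1+\sqrt T)$. By \eqref{eqdZ}, so is $A\,dZ$. So is $\nabla\xi$, because $\nabla_i\xi_\alpha=\cH_{i\alpha}$ and $\nabla_i\xi_1=W^{-2}(\cH_{i1}+Nat_i)$. The last two terms in \eqref{eqControl} are given by
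\begin{align*}
u^{-1}\divg(uAK(\xi))&=(\divg K)(\xi)+\langle K,h\rangle-\beta K(\xi,\xi)\tr h-\xi\big(\beta K(\xi,\xi)\big),\\
\varphi\Delta^{\gbar}f&=W^{-1}\big(\divg\xi-N\xi(t)\big).
\end{align*}
In the first line the coefficient of $h_{11}$ is $\lambda K_{11}$. Hence both expressions obey the required bound.
\end{proof}

\begin{lemma}\label{lmMinimum}
At a minimum point of $t$ we have $e^{2t}\scal^{\hat g}\leq\Pi(1+F^2)$.
\end{lemma}

\begin{proof}
At such a point $e^{2t}\scal^{\hat g}\leq\scal^{\gbar}$. Let $\varphi_0=\min\varphi$ and $\gbar_0=g+\varphi_0^2df^2$. The function $\theta=\varphi^2-\varphi_0^2\geq0$ vanishes there together with its gradient. So, at this point,
\[
\scal^{\gbar}-\scal^{\gbar_0}=\hess^{\gbar}\theta\,(\overline\nabla f,\overline\nabla f)-|df|^2_{\gbar}\,\Delta^{\gbar}\theta\leq0.
\]
Put $x=\sum\cH_{\alpha\alpha}$. The Gauss equation for the graph of $\varphi_0f$ gives
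\[
\scal^{\gbar_0}=\scal^g-2\mathrm{Ric}(\xi,\xi)+(\tr_{\gbar}\cH)^2-|\cH|^2_{\gbar}\leq C+x^2+2xW^{-2}\cH_{11}.
\]
Now $W^{-2}\cH_{11}=c\,(F+\tr_AK-x)$ with $c=(\lambda W^2)^{-1}\in[1,1+N]$. So the right-hand side is at most $C+c\,(F+\tr_AK)^2$.
\end{proof}

\subsection{An elliptic system}
We now assume the hypotheses of Theorem \ref{thmReduction}, and first make the choices which do not depend on $N$.

Let $r$ be the distance to $\partial M$, continued by the coordinate $r\in[-1,0]$ on the collars. Extend $g$ as $dr^2+g_r$, with $g_r$ constant near $r=-1$. Extend $K$ so that it vanishes near $r=-1$. Then, as in \cite{AM}, subtract from $K$ a large multiple of $\iota\,\theta(r)g$, where $\theta$ is smooth, zero for $r\geq0$, positive for $r<0$ and constant near $-1$. For some $r_1>0$, the level sets of $r$ then satisfy $H_r+\iota\tr_{g_r}K<0$ when $-1\leq r\leq r_1$.

Choose a compact set $\cK\supset\{r\leq r_1\}$ such that $\mu-|J|>(\tr K)^2$ on the closure of its complement. Choose $\delta>0$ such that
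\begin{equation}\label{eqDelta}
H_r+\iota\tr_{g_r}K\leq-4\delta\quad\text{for }r\leq r_1,\qquad 4\delta|\tr K|<\mu-|J|\quad\text{on }\cK\cap M.
\end{equation}
By completeness, there is a smooth compactly supported $\varrho\geq0$ with $\varrho=1/\delta$ on $\cK$ and $|d\varrho|\leq1/8$. Set
\[
M_1=\{\dist(\cdot,\supp\varrho)\leq3\},\qquad U=\{1<\dist(\cdot,\supp\varrho)<3\}.
\]
Take a larger compact smooth domain, and modify the data outside $M_1$ so that $g$ is a product and $K=0$ near its outer boundary. Let $\widetilde M$ be its double along the whole boundary. We work on this closed manifold, with functions invariant under the reflection. Finally, fix $\zeta_0:\widetilde M\to[0,1]$ supported in the collars and equal to $1$ near $\partial M^+$, and $\kappa_0:\bR\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, both smooth.

The remaining parameters are chosen in the following order: $L$ large, then $N$ large, then $\eta>0$ small. We set
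\begin{gather*}
\eps=N^{-L},\quad\kappa=\kappa_0(Z-N^{3/2}),\quad\mathfrak p=N^L\kappa_0(\varphi-2),\quad\psi=(\varrho+N^{-3})^{-1},\\
\Gamma(x,f)=\psi\tanh(f/\eta)+N^3\zeta_0\tanh(f-2\iota\delta/\eps).
\end{gather*}
Thus $\psi\leq\delta$ on $\cK$, $\psi=N^3$ outside $\supp\varrho$, and $|d\psi|\leq\psi^2/8$. The system to be solved is
\begin{equation}\label{eqSystem}
\left\{\begin{aligned}
\tr_A(\cH-K)&=\eps f+\Gamma(x,f),\\
\divg\big(uA(dZ-\kappa K(\xi))\big)&=u\Big(\frac1N+\frac\eps2\xi(f)-\kappa\mathfrak p\Big).
\end{aligned}\right.
\end{equation}
The term $\mathfrak p$ will keep $t$ positive, the factor $\kappa$ will bound $Z$ from above, and $\Gamma$ will make $f$ negligible on $U$. We will often use
\begin{equation}\label{eqXif}
\xi(f)=\frac{W^2-1}{\varphi W}\geq\frac{\max\{W-1,a^2\}}{\varphi}.
\end{equation}

\begin{proposition}\label{propExistence}
System \eqref{eqSystem} has a smooth solution with $|\eps f|\leq C$, $\varphi>2$ and $Z\leq N^{3/2}+1$. For fixed $N$, the $C^{1,1/2}$ norms of $f$ and $Z$ are bounded independently of $\eta$.
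\end{proposition}

For given $df$, the map $t\mapsto Z$ is a diffeomorphism of $\bR$. So we may take $(f,Z)\in C^{1,1/2}\times C^{0,1/2}$ as unknowns, and all coefficients are smooth functions of $(x,Z,df)$. For $s,s'\in[0,1]$, map $(f,Z)$ to the unique solution $(\tilde f,\tilde Z)$ of the linear equations
\begin{align*}
\frac\varphi W\tr_A\hess\tilde f-\eps\tilde f&=s\big(\tr_AK+\Gamma(x,f)\big),\\
\divg\big(uA(d\tilde Z-s\kappa K(\xi))\big)-u\tilde Z&=su\Big(\frac1N+\frac\eps2\xi(f)-Z\Big)-s'u\kappa\mathfrak p.
\end{align*}
By the Schauder estimates this map is continuous and compact. It vanishes identically when $s=s'=0$. We first increase $s'$ to $1$ with $s=0$, and then increase $s$ to $1$. Fixed points are smooth by bootstrapping. They solve the system with $(sK,s\Gamma)$ in place of $(K,\Gamma)$, and with right-hand side $uG$ in the second equation, where
\[
G=(1-s)Z+s\Big(\frac1N+\frac\eps2\xi(f)\Big)-s'\kappa\mathfrak p.
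\]
By the Leray--Schauder theorem \cite[Theorem 11.6]{GT}, Proposition \ref{propExistence} follows from the next two claims.

\begin{claim}\label{clBounds}
Every fixed point satisfies $|\eps f|\leq C$, $Z\leq N^{3/2}+1$ and $t\geq0$. If $s'=1$, then $\varphi>2$.
\end{claim}

\begin{proof}
When $|\eps f|>2\delta$, the function $\Gamma$ has the sign of $f$. So the maximum principle gives $|\eps f|\leq\max\{2\delta,\sup|\tr K|\}$. At a maximum point of $Z$ with $Z>N^{3/2}+1$, we would have $\kappa=0$ nearby and $G>0$, which is impossible. If $s=0$, then $f=0$, and $Z=qt\geq0$ by the minimum principle.

Assume now that $s'=1$. By \eqref{eqControl},
\[
u^{-1}\big|\divg\big((1-\kappa)uAK(\xi)\big)\big|\leq\Pi(1+\sqrt T)\,\mathbf 1_{\{Z\geq N^{3/2}\}}.
\]
Here and in the next formula, all quantities refer to the data $(g,sK)$. Then \eqref{eqIdentity} yields
\begin{equation}\label{eqLower}
\begin{aligned}
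e^{2t}\big(\scal^{\hat g}+nq\big)&\geq2(\mu-|J|)+nq(e^{2t}-1)+2\xi(F)+F^2+2F\tr K\\
&\qquad+\tfrac12T-2G-\Pi\,\mathbf 1_{\{Z\geq N^{3/2}\}}.
\end{aligned}
\end{equation}
We have $|F|\leq\Pi$. Since $\Gamma$ is non-decreasing in $f$, we also have $\xi(F)\geq\eps\xi(f)-\Pi$. Suppose that $\min\varphi\leq2$. At a minimum point, Lemma \ref{lmMinimum} and \eqref{eqLower} give
\[
\eps\xi(f)+2\kappa N^L\leq\Pi.
\]
If $Z\leq N^{3/2}$ there, then $\kappa=1$, and this is false for $L$ large. Otherwise $\log W\geq N^{3/2}-1$, and it is false for $N$ large by \eqref{eqXif}.
\end{proof}

\begin{claim}
For fixed $N$, the fixed points are bounded in $C^{1,1/2}\times C^{1,1/2}$, independently of $s$, $s'$ and $\eta$.
\end{claim}

\begin{proof}
By Claim \ref{clBounds}, the quantities $t$, $W$ and $df$ are bounded. So both equations are uniformly elliptic with bounded data. The De Giorgi--Nash theorem bounds $Z$ in $C^{0,\gamma}$ for some $\gamma\in(0,1)$.

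Suppose that the seminorms $R_j=[df_j]_\gamma$ tend to infinity along a sequence. Take pairs of points where the H\"older quotient is at least $R_j/2$. Rescale around the first point by the length $R_j^{-1/\gamma}$, scaling $f_j$ so that $|df_j|$ is unchanged. The rescaled coefficients are uniformly H\"older continuous. Hence, after subtracting constants, the rescaled functions are bounded in $W^{2,p}_{loc}$ for all $p$. The rescaled distance between the two points is bounded above because $df_j$ is bounded, and bounded below because of the $W^{2,p}$ estimate.

A subsequence therefore converges in $C^1_{loc}$ to a function $f_\infty$ on $\bR^n$ whose gradient is bounded and not constant. The rescaled $Z_j$ converge to a constant. So $f_\infty$ solves a uniformly elliptic equation $A^{ij}(df_\infty)\partial_i\partial_jf_\infty=0$ with smooth coefficients, and it is smooth. Apply the interior H\"older estimate for the gradient \cite[Theorem 13.6]{GT} to $R^{-1}f_\infty(R\,\cdot)$, and let $R\to\infty$. This shows that $df_\infty$ is constant, a contradiction.

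The coefficients are thus bounded in $C^{0,\gamma}$. Linear theory \cite[Theorems 9.11 and 8.32]{GT} bounds $f$ in every $W^{2,p}$, and $Z$ first in $C^{1,\gamma}$ and then in $C^{1,1/2}$.
\end{proof}

\subsection{Construction of the metric}
Let $(f,t)$ be the solution given by Proposition \ref{propExistence}. Since $qt\leq Z$, we have $\varphi\leq\Phi:=\exp(N^{5/2})$.

\begin{claim}\label{clCore}
We have $|f|\leq\eta$ on $U$, and $|\eps f|\geq\delta$ on the collars.
\end{claim}

\begin{proof}
Let $x_0\in U$, let $\ell$ be the distance to $x_0$, and work on a ball of small fixed radius around $x_0$. With $\gamma=N^{11/4}$, set
\[
k(\ell)=\frac{\cosh(\gamma\ell)-1}{\gamma\Phi}.
\]
For $N$ large, $k>2\sup|f|$ on the boundary of the ball, so $f-k$ has an interior maximum. At that point $\hess f\leq Ck''g$ and
\[
\frac\varphi W=(\varphi^{-2}+k'^2)^{-1/2}\leq\frac\Phi{\cosh(\gamma\ell)}=\frac\gamma{k''}.
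\]
Hence $F\leq C\gamma<N^3/2$ there. Since $\psi=N^3$, this forces $f\leq\eta$ at that point, and so $f(x_0)\leq\eta$. The lower bound is symmetric. The same argument at points of $\partial M^+$ gives $|f-2\iota\delta/\eps|\leq1$ on $\partial M^+$.

Consider a collar with $\iota=1$; the other case follows by changing the signs of $f$ and $K$. Fix a function $k(r)$ on $[-1,r_1]$, independent of $N$, with
\[
k'<0,\qquad k(-1)=3\delta/2,\qquad k(0)=\delta,\qquad k(r_1)<-\sup|\eps f|.
\]
If $\eps f-k$ has a negative minimum, then this minimum is interior. At that point $\xi=-a\partial_r$ and $W\geq|k'|/\eps$. So, by \eqref{eqDelta},
\[
F\geq-aH_r+\lambda a\frac{k''}{|k'|}-\tr_{g_r}K-\lambda K_{11}\geq4\delta-C\eps^2.
\]
But $\eps f<3\delta/2$ there, so that $F=\eps f+\Gamma\leq5\delta/2$. This contradiction shows that $\eps f\geq k$.
\end{proof}

Where $\eps f$ is not small, the energy condition does not control the right-hand side of \eqref{eqLower}. We deal with this region by scaling the metric up. Fix a smooth $w_0:\bR\to[0,1]$ which vanishes near $0$ and equals $1$ outside $(-\delta,\delta)$. Set
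\[
w=Nw_0(\eps f),\qquad g_\eta=e^{2w}\hat g.
\]

\begin{claim}\label{clCurvature}
There is a constant $c>0$ such that $e^{2t+2w}(\scal^{g_\eta}+nq)\geq c$ on $M_1$, for $N$ large and $\eta$ small.
\end{claim}

\begin{proof}
We have $|df|_{\gbar}=a/\varphi\leq1$. By \eqref{eqControl}, for $L$ large,
\begin{align*}
e^{2t+2w}\scal^{g_\eta}-e^{2t}\scal^{\hat g}&=-2q\Delta^{\gbar}w-q(q-1)\langle2\,dt+dw,dw\rangle_{\gbar}\\
&\geq-\eps\Pi(1+\sqrt T)\geq-\frac T2-\frac1N.
\end{align*}
Together with \eqref{eqLower}, this bounds $e^{2t+2w}(\scal^{g_\eta}+nq)$ from below by
\begin{equation}\label{eqFinal}
\begin{aligned}
&2(\mu-|J|)+nq(e^{2t+2w}-1)+\eps\xi(f)+2\xi(\Gamma)\\
&\qquad+F^2+2F\tr K-\frac3N-\Pi\,\mathbf 1_{\{Z\geq N^{3/2}\}},
\end{aligned}
\end{equation}
where $\xi(\Gamma)$ is the derivative of $x\mapsto\Gamma(x,f(x))$.

The expression \eqref{eqFinal} is always at least $e^{2t+2w}+\eps\xi(f)-\Pi$. This exceeds $1$ where $|\eps f|\geq\delta$, since $w=N$ there. It also exceeds $1$ where $Z\geq N^{3/2}$. Indeed, there either $t\geq N^{1/4}$, or $\log W\geq N^{3/2}-qN^{1/4}$ and $\log\varphi\leq N^{5/4}$, in which case \eqref{eqXif} applies.

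By Claim \ref{clCore}, the remaining points lie in $M$. There $F=\eps f+\psi\theta$ with $\theta=\tanh(f/\eta)$, so $F^2\geq\psi^2\theta^2$. By \eqref{eqXif},
\[
2\xi(\Gamma)+\frac12F^2\geq\frac{2\psi(1-\theta^2)a^2}{\eta\Phi}-\frac14a|\theta|\psi^2+\frac12\psi^2\theta^2.
\]
If $|\theta|\geq1/2$, the sum of the last two terms is non-negative. If $|\theta|<1/2$, the sum of the first two is at least $-\eta\Phi\psi^3$, which exceeds $-1/N$ for $\eta$ small. So \eqref{eqFinal} is at least
\[
2(\mu-|J|)+\frac12F^2+2F\tr K-\frac4N.
\]
In $\cK$ we have $|F|\leq2\delta$, and we conclude by \eqref{eqDelta}. Outside $\cK$ we use $\frac12F^2+2F\tr K\geq-2(\tr K)^2$.
\end{proof}

\begin{claim}\label{clLimit}
Along a sequence $\eta\to0$, the metrics $g_\eta$ converge in $C^1_{loc}(U)$ to $e^{2t_0}g$. The function $t_0$ is smooth and positive, and
\[
\Delta t_0+N|dt_0|^2\leq\frac1N.
\]
On each compact subset of $U$ we have $t_0\leq CN^{-1}\log N$, with $C$ independent of $N$.
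\end{claim}

\begin{proof}
Fix $N$. By interpolation between $|f|\leq\eta$ and the $C^{1,1/2}$ bound, $df=O(\eta^{1/3})$ locally in $U$. The function $\Gamma(x,f(x))$ is bounded and has Lipschitz constant $O(\eta^{-1})$. So its $C^{0,1/4}$ norm is $O(\eta^{-1/4})$, and the Schauder estimate gives $\hess f=O(\eta^{-1/4})$. Therefore $df\otimes df\to0$ in $C^1_{loc}(U)$. Also, $Z$ subconverges in $C^1$, and $w=0$ on $U$. Since $t$ is a smooth function of $Z$ and $|df|^2$, the convergence follows. The limit $\varphi_0=e^{Nt_0}\geq2$ satisfies
\[
\frac qN\Delta\varphi_0=\varphi_0\Big(\frac1N-\kappa\mathfrak p\Big).
\]
This gives the smoothness and the differential inequality. It also shows that $(\varphi_0-3)_+$ is subharmonic.

Next, integrate the second equation of \eqref{eqSystem} over $\widetilde M$. We have $u\,\xi(f)=\varphi^2|df|^2$, and $u\leq3(1+\varphi|df|)$ where $\mathfrak p\neq0$. Hence
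\[
\int\Big(\frac uN+\frac\eps2\varphi^2|df|^2\Big)d\mu^g\leq3N^L\int(1+\varphi|df|)\,d\mu^g.
\]
Young's inequality gives $\int\varphi\,d\mu^g\leq CN^{3L+1}$. By the mean value inequality, $\varphi_0\leq CN^{3L+1}$ on compact subsets of $U$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmReduction}]
Fix smooth functions $\zeta_1,\zeta_2:M^+\to[0,1]$, independent of $N$ and supported in $\{\dist(\cdot,\supp\varrho)<3\}$. We require that $\zeta_1=1$ near $\{\dist(\cdot,\supp\varrho)\leq1\}$ and $\zeta_2=1$ near $\supp\zeta_1$. On $\supp(1-\zeta_1)$, set $g'=e^{2\zeta_2t_0}g$. By Claim \ref{clLimit},
\begin{align*}
e^{2\zeta_2t_0}\big(\scal^{g'}+nq\big)&\geq\scal^g+nq+2qN\zeta_2|dt_0|^2\\
&\qquad-C\big(N^{-1}\log N+\zeta_2|dt_0|^2+|d\zeta_2||dt_0|\big)\\
&\geq\scal^g+nq-CN^{-1}\log N,
\end{align*}
where we used $|d\zeta_2|^2\leq C\zeta_2$. Outside $\cK$ we have $\scal^g+nq\geq2\mu-(\tr K)^2>0$, and $g'=g$ outside $M_1$. So $\scal^{g'}>-nq$ for $N$ large. We now fix $N$.

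Define $g^+$ by $\fg^+=\zeta_1\fg_\eta+(1-\zeta_1)\fg'$, using any smooth background metric in \eqref{eqSemilinear}. Second derivatives enter that formula linearly, and $g_\eta\to g'$ in $C^1$ on the closure of $\{0<\zeta_1<1\}$. Therefore, on this set,
\[
\fs(g^+)=\zeta_1\fs(g_\eta)+(1-\zeta_1)\fs(g')+o(1)\qquad\text{as }\eta\to0.
\]
By Claim \ref{clCurvature}, $\fs(g^+)>0$ everywhere for $\eta$ small. We have $g^+\geq g$, because $g_\eta\geq g$, $g'\geq g$, and $g'>g$ on the interpolation region. The boundary $\partial M^+$ is totally geodesic by reflection symmetry. On the collars $g^+\geq e^{2N}g$, so the retraction is $1$-Lipschitz.
\end{proof}

\section{The time-symmetric case}\label{secSymmetric}

In this section we prove the Riemannian statement to which Theorem \ref{thmReduction} reduces the problem.

\begin{proposition}\label{propSymmetric}
If $g$ is admissible with $\fs(g)\geq0$ and $H\leq0$, then $\cE(g,B)\geq0$ for every round ball $B$.
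\end{proposition}

We shrink $B$ to a point, and show that the derivative of the energy is the mass of the region bounded by a minimizing hypersurface. Masses of this kind were introduced in \cite{AL}, and the doubling method for them comes from \cite{ABL}. A similar relation between energy and derivatives of entropy appears in field theory \cite{WallEnergy}.

We may assume $n/2<\tau<n-1$. After applying an isometry of $\bH^n$, we may also assume that $B$ is a hemisphere. Its lapse function $V$ then satisfies $|V|<V^0$ and $b(DV,DV^0)=VV^0$. Set
\[
V_s=\cosh(s)V+\sinh(s)V^0,\qquad X=V^0DV-VDV^0.
\]
The flow $\phi_s$ of the Killing field $X$ satisfies $V\circ\phi_s=V_s$. We cut $X$ off in a compact region, so that $\phi_s$ acts on $M$ and is the identity near $\partial M$. For a smooth compactly supported $h\geq0$, let
\[
\cE_h(s)=\sup_\Omega\Big(\lim_{k\to\infty}I(V_s,\Omega,\chi_k)+2\int_\Omega h\,d\mu^g\Big),
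\]
where $\Omega$ ranges over the competitors associated with $V_s$. The function $h$ will only serve to make the minimizers strictly mean convex near their singularities. We state the claims at $s=0$. They hold for all $s$, uniformly on bounded intervals, after composing with $\phi_s$.

\setcounter{claim}{0}
\begin{claim}\label{clLayer}
There is a constant $C_0$ with the following property, provided that $h$ is sufficiently small in terms of its support. The supremum $\cE_h(0)$ is unchanged if we require $\Omega$ to agree with $\{V>0\}$ outside the layer $\{|V|\leq C_0(V^0)^{-\tau}\}$. It decreases by at most $CR^{n-2-2\tau}$ if we also require this agreement on $\{V^0\geq2R\}$. The constants depend only on the bound for $\rho^{-\tau}(|e|+|De|)$.
\end{claim}

The layer is understood to contain the complement of the end.

\begin{proof}
Suppose that a unit vector field $Y$, defined on $\Omega\setminus E$, extends the outer normal of a domain $E$. By the divergence theorem, replacing $\Omega$ by $\Omega\cap E$ decreases the perimeter by at least $\int_{\Omega\setminus E}\divg Y$. We apply this to $\Omega$ and to its complement.

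A level set of $V(V^0)^\tau$ is the zero set of a function $G=V-c(V^0)^{-\tau}$. On it,
\[
DG=DV+\tau V\frac{DV^0}{V^0},\qquad\hess^bG=(1+\tau)V\Big(b-\tau\frac{dV^0\otimes dV^0}{(V^0)^2}\Big).
\]
Since $|DV^0|<V^0$, we get $1\leq|DG|/\sqrt{1+V^2}\leq1+\tau$. The $g$-unit normal $Y$ of these level sets therefore satisfies
\[
\operatorname{sign}(V)\divg^gY\geq(n-1-\tau)\frac{|V|}{\sqrt{1+V^2}}-C\rho^\tau.
\]
For $C_0$ large, this is positive on the closure of the complement of the layer, and so exceeds $h$ there if $h$ is small. This proves the first assertion.

Next, let $G_\pm=V\pm C_0\,\kappa_0(V^0/R-1)(V^0)^{-\tau}$, with $\kappa_0$ as in Section \ref{secReduction}. On $\{V^0\geq R\}$, replace $\Omega$ by $(\Omega\cap\{G_+>0\})\cup\{G_->0\}$. The unit normals of the level sets of $G_\pm$ have divergence $O(\rho^\tau)$ in the layer, whose width is $O(\rho^\tau)$. So the perimeter increases by at most $C\int_{\Sigma_V\cap\{V^0\geq R/2\}}\rho^{2\tau}dA^b\leq CR^{n-2-2\tau}$.
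\end{proof}

By Claim \ref{clLayer} and \eqref{eqTail}, $\cE_h(0)$ is approximated by a supremum involving one fixed cutoff and competitors prescribed outside one fixed compact set. This supremum is finite. It is continuous under uniform convergence of metrics with bounded gradients, and it is continuous in $s$ when transported by $\phi_s$. It follows that $\cE_h$ is finite and continuous. It also follows that $\cE(g_j,B)\to\cE(g,B)$ for the metrics of Proposition \ref{propDensity}, for which the approximation is uniform in $j$. So from now on we assume that $g$ is smooth, $e\in C^\infty_\tau$ and $H<0$.

Minimize $\operatorname{Area}(\partial\Omega)-\int_\Omega h$ among competitors prescribed on $\{V^0\geq R\}$, and let $R\to\infty$. We obtain a set $\cW$ which minimizes this functional under compact perturbations and agrees with $\{V>0\}$ outside the layer. We use the standard regularity theory \cite{Maggi}. In the interior of $M$, the hypersurface $\partial\cW$ is smooth, with outward mean curvature $h$, outside a closed singular set. A point at which it is touched by a ball contained in $\cW$ is regular, because a tangent cone there lies in a half-space.

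Since the width of the layer tends to zero, De Giorgi's theorem shows that $\partial\cW$ is a graph over $\Sigma_V$ outside a compact set independent of $h\leq1$. We take $h>0$ on a neighborhood of this set and of $\partial M$. By the Schauder estimates, the graph function $z_0$ belongs to $C^\infty_\tau$.

\begin{claim}\label{clGauge}
Without changing the function $\cE_h$, we may assume that, outside a compact set, $\cW=\{V>0\}$ and $DV$ is $g$-orthogonal to $\Sigma_V$.
\end{claim}

\begin{proof}
Use Fermi coordinates $(y,z)$ around $\Sigma_V$. Let $y_0(y)\in T_y\Sigma_V$ be such that $\partial_z+y_0$ is $g$-normal to the graph. Then $y_0\in C^\infty_\tau$. Cut $y_0$ and $z_0$ off on a large compact set, and let $\theta(z)$ be compactly supported and equal to $1$ near $0$. The map
\[
\Psi(y,z)=\big(\exp_y(z\theta(z)y_0(y)),\ z+\theta(z)z_0(y)\big)
\]
is a diffeomorphism of $M$, equal to the identity on $\supp h$. It has the form $\exp^b\zeta$ with $\zeta\in C^\infty_\tau$. The pair $(\Psi^*g,\Psi^{-1}\cW)$ has the required properties.

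It remains to compare the energies. We have $\Psi^*g-b=e+\mathcal L_\zeta b$ modulo $C^\infty_{2\tau}$, and $\cS(\mathcal L_\zeta b)=0$. Let $\Omega$ be a competitor which agrees with $\{V_s>0\}$ near $\supp\zeta$. By \eqref{eqParts}, the terms linear in $\zeta$ cancel in $I(V_s,\Omega,\chi_k)$. So its limit changes by at most $C\int_{\Sigma_{V_s}\cap\supp\zeta}\rho^{2\tau}dA^b$.

Now cut $\zeta$ off on larger and larger compact sets. This changes $\Psi^*g$ by compactly supported diffeomorphisms, which do not affect $\cE_h$. The error above tends to zero, and every competitor eventually satisfies the condition on $\supp\zeta$. Hence $\cE_h(s)$ does not decrease when $g$ is replaced by $\Psi^*g$. The same argument applies to $\Psi^{-1}$.
\end{proof}

From now on we take the $\chi_k$ to be functions of $V^0$.

\begin{claim}\label{clDerivative}
The limit $\displaystyle\mathfrak m=\lim_{k\to\infty}\int_{\{V>0\}}\bU(e,V^0)(-D\chi_k)\,d\mu^b$ exists, and
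\[
\cE_h(s)\geq\cE_h(0)+\mathfrak m\,s+o(s).
\]
\end{claim}

\begin{proof}
Let $\cW_s=\phi_{-s}(\cW)$ and $i_k(s)=I(V_s,\cW_s,\chi_k)+2\int_{\cW_s}h\,d\mu^g$, and let $i=\lim_ki_k$. Then $i\leq\cE_h$. Equality holds at $s=0$, since $\cW$ is now a minimizing competitor.

Let $k$ be large. On $\Sigma_V\cap\supp d\chi_k$, the vector $D\chi_k$ is tangent to $\Sigma_V$, and $X$ is normal to $\Sigma_V$ for both metrics. So the derivative of the area and volume terms in $i_k$ is their first variation along $-\chi_kX$, which vanishes. The motion of the domain $\{V_s>0\}$ contributes nothing either, since $\bU(e,V)(D\chi_k)=-e(DV,D\chi_k)=0$ on $\Sigma_V$. Thus
\[
i_k'(0)=\int_{\{V>0\}}\bU(e,V^0)(-D\chi_k)\,d\mu^b.
\]
For $\theta=\chi_l-\chi_k$, Equation \eqref{eqParts} gives
\[
(i_l-i_k)(s)=\int\theta\,(V_s)_+\,\cS e\,d\mu^b-\int_{\Sigma_{V_s}}\theta\Big(2\frac{dA^g}{dA^b}-2-\tr_{\Sigma_{V_s}}e\Big)dA^b.
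\]
The last integrand is quadratic in $e$, and $|X|+|DX|=O(\rho^{-1})$. So the $s$-derivative is bounded by a multiple of
\[
\int_{\supp\theta}\rho^{-1}|\cS e|\,d\mu^b+\int_{\Sigma_{V_s}\cap\supp\theta}\rho^{2\tau-1}dA^b.
\]
This tends to zero as $k,l\to\infty$, uniformly for small $s$. Hence $i'(0)=\lim_ki_k'(0)$.
\end{proof}

The next claim is a version of Gromov's smoothing of mean convex domains \cite{Gromov}. We prove it with Richberg's gluing method.

\begin{claim}\label{clSmoothing}
There is a smooth domain $\cW'\subset M$, equal to $\cW$ outside a compact set, whose boundary has non-negative outward mean curvature.
\end{claim}

\begin{proof}
Let $U_0\Subset U_1$ be open sets containing $\partial M$ and the singular set. Let $\zeta:M\to[0,1]$ be smooth, equal to $1$ near $\overline U_1$, and compactly supported in $\{h>0\}$. Let $\ell$ be the distance to the full boundary of $\cW$, as a function on $\cW$. Call a smooth function $f$ \emph{good} if $df\neq0$ and $\hess f$ has negative trace on $\ker df$. For small $\eps$, the function $\ell$ is smooth and good on $\{\ell\leq4\eps\}\cap\supp\zeta\setminus U_0$.

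Let $x\in S:=\{\eps\leq\ell\leq3\eps\}\cap\overline U_0$. A nearest boundary point $y$ either lies on $\partial M$ or is regular. In both cases there is a smooth hypersurface through $y$, outside the interior of $\cW$, whose outward mean curvature is at least a fixed $c>0$. Bend it slightly outwards. The distance $f_x$ to a small piece of it is then smooth near $x$, with $f_x\geq\ell$ and $f_x(x)=\ell(x)$. By the Riccati equation, $\Delta f_x(x)\leq-c/2+C\eps$, so $f_x$ is good near $x$.

Add $\dist(\cdot,x)^4$ to $f_x$ and subtract a small constant. By compactness, we obtain finitely many good functions $f_i\geq\ell-\eps/4$ on closed balls $B_i\subset U_1$, such that $f_i>\ell$ on $\partial B_i$ and the sets $\{f_i<\ell\}$ cover $S$.

If $f$ is good on a compact set and $\gamma$ is large, then
\[
\hess e^{-\gamma f}=\gamma e^{-\gamma f}(\gamma\,df\otimes df-\hess f)
\]
has positive trace on \emph{every} hyperplane. This property is preserved by regularized maxima, which are convex and non-decreasing in each argument. Define $e^{-\gamma\tilde\ell}$ as a sufficiently sharp regularized maximum of $e^{-\gamma\ell}$ and the $e^{-\gamma f_i}$. It does not involve $f_i$ near $\partial B_i$, nor $\ell$ near $S$. So $\tilde\ell$ is smooth on $\{\eps<\ell<3\eps\}\cap U_1$, it equals $\ell$ outside $\bigcup B_i$, and $\ell-\eps/2\leq\tilde\ell\leq\ell$.

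Take a regular value $\eps'\in(3\eps/2,2\eps)$ of $\tilde\ell$, and let $\cW'$ be the closure of $\{\tilde\ell>\eps'\zeta\}$. In $U_1$ its boundary is a regular level set of $e^{-\gamma\tilde\ell}$, and so is strictly mean convex. Outside $U_1$ it is the normal graph of $\eps'\zeta$ over $\partial\cW$. Its mean curvature there is $h+O(\eps)>0$ on $\supp\zeta$, and $h$ elsewhere.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{propSymmetric}]
Double the unbounded component of $\cW'$ along its boundary. The reflection in $\Sigma_V$ provides a chart at infinity, in which the doubled metric is Lipschitz by Claim \ref{clGauge}. Its scalar curvature is that of $g$ on each half, plus $4H_{\partial\cW'}\,dA^g\geq0$ on the interface (see \cite{LL}). So the double is admissible, with $\fs\geq0$. Its mass for the lapse function $V^0$ is $2\mathfrak m$. Proposition \ref{propPMT} gives $\mathfrak m\geq0$.

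Fix $s_0<0$, and choose $h$ so that all of the above holds for every $s\in[s_0,0]$. By Claim \ref{clDerivative}, the continuous function $\cE_h$ has non-negative lower right Dini derivative. Hence $\cE_h(0)\geq\cE_h(s_0)$. Scaling $h$ to zero gives $\cE(g,B)\geq\cE_0(s_0)$.

As $s_0\to-\infty$, the half-space $\Omega=\{V_{s_0}>0\}$ leaves every compact set, and so is itself a competitor. Apply \eqref{eqTail} with $\chi'=\chi_k$ and with a fixed cutoff $\chi$ vanishing near $\overline\Omega$. We have $V_{s_0}\leq e^{s_0}V^0$, and the integral of $\rho^{2\tau}$ over $\Sigma_{V_{s_0}}$ is $O(\cosh^{-2\tau}s_0)$. Therefore $\lim_kI(V_{s_0},\Omega,\chi_k)$ tends to zero as $s_0\to-\infty$, and $\cE(g,B)\geq0$.
\end{proof}

\section{Positivity under the dominant energy condition}\label{secMain}

\begin{theorem}\label{thmMain}
Let $(M,g,K)$ be an initial data set of dimension $n\geq3$ whose boundary is empty or weakly trapped. Assume that $g$ is admissible of order $\tau>n/2$, that $|K|=O(\rho^\tau)$, and that $\mu\geq|J|$. Then
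\[
\cE(g,B)\geq0\qquad\text{for every round ball }B\subset\bS^{n-1}.
\]
In particular, $P(e,v_B)\geq2\cA(B)$ if $\tau>n-2$, which is automatic for $n\leq4$. If $g$ has Wang's asymptotics, then $n\int_Bm\,v_B\,d\mu^\sigma\geq2\cA(B)$.
\end{theorem}

\begin{proof}
We first make the hypotheses strict. Fix $0<\gamma<\min\{1,2\tau-n\}$. By \eqref{eqPowers}, the function $w_1=(V^0)^{-n}-(V^0)^{-n-\gamma}$ satisfies
\begin{equation}\label{eqSuper}
-\Delta^gw+nw-|K||dw|\geq c\rho^{n+\gamma}
\end{equation}
near infinity, for some $c>0$. Compose $w_1$ with a concave non-decreasing function which is the identity near $0$ and is constant beyond a small value. This gives a positive function $w$ on $M$, constant on a large compact set, which satisfies \eqref{eqSuper} everywhere with a smaller $c$. After a small modification near $\partial M$, it also satisfies $\partial_\nu w<0$.

For $s>0$, set $g_s=e^{2sw}g$ and $K_s=e^{sw}K$. Then $J_s=e^{-sw}(J+qsK(\nabla w))$, and
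\[
e^{2sw}(\mu_s-|J_s|_{g_s})\geq\mu-|J|+qs\big(-\Delta^gw+nw-|K||dw|\big)-\frac{q(q-1)}2s^2|dw|^2.
\]
For small $s$ this is at least $cs\rho^{n+\gamma}$. Since $(\tr K_s)^2=O(\rho^{2\tau})$ and $2\tau>n+\gamma$, both energy conditions of Theorem \ref{thmReduction} hold. The boundary is strictly trapped, because $H+\iota\tr_{\partial M}K$ is replaced by $e^{-sw}(H+\iota\tr_{\partial M}K+qs\,\partial_\nu w)$. Finally, $g_s$ is admissible of order $\min\{\tau,n\}$, since $-\Delta^gw+nw=O(\rho^{n+\gamma})$.

Let $g^+$ be the metric obtained from $(g_s,K_s)$ by Theorem \ref{thmReduction}. It equals $g_s$ near infinity, so it is admissible. By Proposition \ref{propSymmetric}, $\cE(g^+,B)\geq0$.

If $\Omega$ is a competitor in $M^+$, the retraction pushes it forward to the competitor $\Omega\cap M$ in $M$. Since $g_s\geq g$, the retraction is $1$-Lipschitz from $g^+$ to $g$. Hence
\[
\int_{\partial(\Omega\cap M)}\chi_k\,dA^g\leq\int_{\partial\Omega}\chi_k\,dA^{g^+}.
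\]
Near infinity, $g^+-g$ and its first derivative are $O(s\rho^n)$. Choose the $\chi_k$ with gradients supported in annuli of unit width. Then the $\bU$-terms in $I$ for the two metrics differ by at most $Cs$ when $k$ is large. It follows that
\[
\cE(g,B)\geq\cE(g^+,B)-Cs\geq-Cs,
\]
and we let $s\to0$. The last two assertions follow from Lemma \ref{lmSplit} and \cite[Proposition 4.4]{GS}.
\end{proof}

\begin{remark}
Equality is attained by data which are not time-symmetric. Let $f$ be small in $C^2$ and compactly supported in $\{V>0\}\subset\bH^n$. Then $g=b-V^2df^2$ is induced on a slice of anti-de Sitter space. The hyperplane $\Sigma_V$ is still minimizing, because the mean curvature of the level sets of $V$ keeps the sign of $V$. So $\cE(g,B)=0$. On the other hand, $\cE(g,B')>0$ for every smaller ball $B'$ on whose hyperplane $f$ is not constant. Thus the monotonicity behind Section \ref{secSymmetric} fails on general slices, and that argument cannot be applied to them directly.
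\end{remark}

\end{document}
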